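# Exactly extremal rotating black holes with scalar hair

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Einstein–Klein–Gordon (EKG) system has asymptotically flat rotating black holes with scalar hair and exactly zero surface gravity. They form real-analytic families that bifurcate from extremal Kerr. For azimuthal numbers $m=1,2$ there is a family for every one of Hod's scalar clouds, and for $3\le m\le6$ there is one for the lowest parity-odd cloud. All have the near-horizon geometry of extremal Kerr and extend continuously through the horizon. On the even families with $\ell=m$, the curvature seen along ingoing light rays diverges. On all the odd families, the solution continues across the horizon with bounded curvature into an exact extremal Kerr interior. The proofs use no numerical input.

## I. Introduction

A static spherical black hole (BH) cannot support a massive complex scalar field [1]. Herdeiro & Radu (hereafter HR) discovered numerically that a rotating BH can, provided that the field is synchronized with the horizon [2,3]. García, Gourgoulhon, Grandclément and Salgado [4] confirmed this with spectral methods in quasi-isotropic coordinates (QIC), and computed sequences of hairy BH's with small surface gravity $\kappa$. Their scheme cannot reach $\kappa=0$, because the horizon then shrinks to the coordinate point $r=0$. They left that case for future work.

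On the mathematical side, Chodosh & Shlapentokh-Rothman [5] constructed hairy BH's bifurcating from *subextremal* Kerr, for large $m$. They asked whether the same is possible for extremal Kerr (Open problem 4 of [5]). Hod [6] found the relevant linear solutions, or *clouds*, and HR found numerical evidence for nonlinear extremal solutions [3]. We know of no existence proof.

The goal of this paper is to give one, and to determine how regular the resulting horizon is. The difficulty is that a degenerate horizon lies at the end of an infinite throat. Along the throat the linearized Einstein equations have a zero mode, and the scalar field behaves as a generally non-integer power of $r$. Our approach has two ingredients: a) we treat the throat as a cylindrical end, fix the horizon angular momentum, and remove the zero mode by equatorial symmetry; b) we integrate one metric potential from the axis, so that axis regularity holds throughout the construction.

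Section II gives the equations and boundary conditions, and Section III the global quantities. Section IV states the two theorems and constructs the solutions. Section V analyzes the horizon. Section VI compares with earlier work and Section VII concludes. Three lemmas are proved in the appendices.

## II. Formalism and field equations

With $G=c=\hbar=1$, the EKG system is

$$R_{ab}=8\pi\Big(\nabla_{(a}\Psi^*\nabla_{b)}\Psi+\tfrac12\mu^2|\Psi|^2g_{ab}\Big),\qquad \Box\Psi=\mu^2\Psi .\tag{1}$$

We use the QIC ansatz of [4], with $\Omega=-\beta^\varphi$ and a rescaled real amplitude $\phi$:

$$g=-N^2dt^2+A^2(dr^2+r^2d\theta^2)+B^2r^2\sin^2\theta\,(d\varphi-\Omega dt)^2,\qquad \Psi=\frac{\phi(r,\theta)}{\sqrt{8\pi}}\,e^{i(\omega t-m\varphi)}.\tag{2}$$

From now on $s=\ln r$ and $\nabla=(\partial_s,\partial_\theta)$. We set

$$W=NB,\quad \sigma=Wr\sin\theta,\quad X=B^2r^2\sin^2\theta,\quad \Gamma=A^2r^2,$$

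$$\Theta=\frac{X^2}{\sigma}(\partial_\theta\Omega,-\partial_s\Omega),\qquad V=\mu^2+\frac{m^2}{X}-\frac{(\omega-m\Omega)^2}{N^2}.$$

Let $\mathcal L_d=\partial_\theta^2+(d-1)\cot\theta\,\partial_\theta$ be the Laplacian of $S^d$ on functions of $\theta$. Then $P_d=\partial_s^2+(d-2)\partial_s+\mathcal L_{d-1}$ is $r^2$ times the Laplacian of $\mathbb R^d$.

The three $(t,\varphi)$ components of the Einstein equation, and the Klein–Gordon equation, read (cf. [4,7])

$$P_4W=-W\Gamma V\phi^2,\quad\text{that is,}\quad \nabla^2\sigma=-\sigma\Gamma V\phi^2,\tag{3}$$

$$\nabla\cdot\Big(\frac{X^2}{\sigma}\nabla\Omega\Big)=-j,\qquad j=2m\sigma\Gamma\,\frac{\omega-m\Omega}{N^2}\,\phi^2,\tag{4}$$

$$P_3\ln X+\nabla\ln W\cdot\nabla\ln X+\frac{|\Theta|^2}{X^2}=-\Gamma\Big(\frac{2m^2}{X}+\mu^2\Big)\phi^2,\tag{5}$$

$$P_3\phi+\nabla\ln W\cdot\nabla\phi=\Gamma V\phi .\tag{6}$$

We replace $\Gamma$ by the function $\psi$ defined through $\Gamma=|\nabla\sigma|^2N^{-2}e^{\psi}$. Equivalently,

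$$\frac{A^2}{B^2}=\Upsilon e^\psi,\qquad \Upsilon=\sin^2\theta\,(1+\partial_s\ln W)^2+(\cos\theta+\sin\theta\,\partial_\theta\ln W)^2 .$$

Thus the axis has no conical singularity exactly when $\psi=0$ there.

Put $\zeta=s+i\theta$, $\partial=\frac12(\partial_s-i\partial_\theta)$ and $\Theta_\zeta=\frac12(\Theta_s-i\Theta_\theta)$. The trace-free meridional part of the Ricci tensor is

$$R_{\zeta\zeta}=-\frac{\partial^2\sigma}{\sigma}+\frac{\partial\sigma}{\sigma}\,\partial\ln(\Gamma X)-\frac{(\partial X)^2+\Theta_\zeta^2}{2X^2}.$$

Let $\mathcal E_{ab}$ be the left side minus the right side of the Einstein equation in (1). Using (3) and $X=\sigma^2/N^2$, we obtain

$$\sigma\mathcal E_{\zeta\zeta}=\partial\sigma\,(\partial\psi-\mathcal C),\qquad 
\mathcal C=\frac{\sigma}{\partial\sigma}\Big[2(\partial\ln N)^2+\frac{\Theta_\zeta^2}{2X^2}+(\partial\phi)^2\Big]+\frac{\sigma\,\Gamma V\phi^2}{4\,\bar\partial\sigma}.\tag{7}$$

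**Lemma 1.** *Suppose that $N,A,B,\Omega$ and $\phi/\sin^m\theta$ are smooth and even across the axis, that $\nabla\sigma\neq0$, and that (3)–(6) hold together with*

$$\psi=-2\int_0^\theta \operatorname{Im}\mathcal C\,d\theta'.\tag{8}$$

*Then (1) holds.*

*Proof.* By (3)–(5) and circularity, only the meridional block of $\mathcal E_{ab}$ can be nonzero. Let $\tau$ be its trace. By (6) and the Bianchi identity, $\mathcal E_{ab}-\frac12\tau g_{ab}$ is divergence free. This gives

$$\bar\partial(\sigma\mathcal E_{\zeta\zeta})=-\tfrac14\Gamma\tau\,\partial\sigma .$$

By (8), the function $\mathsf e=\partial\psi-\mathcal C$ is real. Dividing the last identity by $\partial\sigma$ and taking imaginary parts gives

$$\partial_\theta\mathsf e+\operatorname{Im}\Big(\frac{\nabla^2\sigma}{2\,\partial\sigma}\Big)\mathsf e=0 .$$

At $\theta=0$ we have $\partial_s\psi=0$ and $\mathcal C=0$, so $\mathsf e=0$ there. Hence $\mathsf e\equiv0$, and then $\tau\equiv0$. ∎

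### A. Boundary (regularity) conditions

A subscript $0$ denotes extremal Kerr with $M=J=1$, whose Boyer–Lindquist radius is $1+r$. With

$$\Sigma=(1+r)^2+\cos^2\theta,\qquad \Pi=[(1+r)^2+1]^2-r^2\sin^2\theta,\qquad Z=\Pi/\Sigma,$$

it is given by

$$W_0=1,\quad \Gamma_0=\Sigma,\quad X_0=Z\sin^2\theta,\quad \Omega_0=\frac{2(1+r)}{\Pi},\quad e^{\psi_0}=\frac{\Sigma^2}{\Pi},$$

$$\Theta_0=\nabla Y_0,\qquad Y_0=2\cos^3\theta-6\cos\theta-\frac{2\cos\theta\sin^4\theta}{\Sigma}.$$

The horizon is the end $s\to-\infty$. We look for solutions of the form

$$X=X_0e^u,\qquad \Theta=\nabla\big(Y_0+X_0\sin^2\theta\;y\big)+(0,\,X_0\sin\theta\;\xi),\qquad \phi=\sqrt\eta\,\sin^m\!\theta\,f,\tag{9}$$

where $\eta$ is a small parameter and $u,y,\xi,f$ are even across the axis and vanish at both ends. Then $\Theta=X_0(\sin^2\theta\,T_1,\ \sin\theta\,T_2)$, with

$$T_1=T_{1,0}+\partial_sy+y\,\partial_s\ln Z,\qquad T_2=T_{2,0}+\sin\theta\,\partial_\theta y+(4\cos\theta+\sin\theta\,\partial_\theta\ln Z)\,y+\xi .$$

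The Kerr terms $T_{i,0}$ are smooth, even across the axis, and $O((1+r)^{-2})$. The definition of $\Theta$ becomes

$$\nabla\Omega=G\,(-T_2,\ \sin\theta\,T_1),\qquad G=rWe^{-2u}/Z .\tag{10}$$

We impose the synchronicity condition $\omega=m\Omega_H$ by replacing $\omega-m\Omega$ everywhere with $mK$, where

$$K=\int_{-\infty}^sGT_2\,ds'.$$

Equation (4), which says $\partial_s\Theta_\theta-\partial_\theta\Theta_s=j$, and the integrability condition of (10) are then replaced by

$$\xi=\frac{2m^2\eta}{Z}\int_{-\infty}^s\frac{Ze^u\,\Gamma K}{rW}\,\sin^{2m-2}\!\theta\,f^2\,ds',\tag{11}$$

$$\frac1G\Big[\partial_s(GT_1)+\frac{\partial_\theta(GT_2)}{\sin\theta}\Big]=0 .\tag{12}$$

Equation (6) becomes

$$(\partial_s^2+\partial_s+\mathcal L_{2m+2})f+\nabla\ln W\cdot\nabla f-\mathcal Uf=0,\tag{13}$$

$$\mathcal U=m(m+1)-m\cot\theta\,\partial_\theta\ln W+\Gamma\Big(\mu^2-\frac{m^2K^2}{N^2}\Big)+m^2\,\frac{\Upsilon e^\psi-1}{\sin^2\theta}.$$

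### B. Scalar clouds

On extremal Kerr, with $\epsilon^2=\mu^2-m^2/4$, Eq. (13) is $\mathcal Kf=0$, where

$$\mathcal K=\partial_s^2+\partial_s+\mathcal L_{2m+2}-m(m+1)+\tfrac12m^2(r+3)-\epsilon^2\Sigma .\tag{14}$$

Let $S_\ell$, $\ell\ge m$, be the eigenfunctions of $-\mathcal L_{2m+2}+m(m+1)+\epsilon^2\cos^2\theta$, so that $\sin^m\theta\,S_\ell$ are spheroidal harmonics. The eigenvalues $\Lambda_\ell$ increase with $\ell$ and with $\epsilon$, and $0<\Lambda_\ell-\ell(\ell+1)<\epsilon^2$. Let $p_\ell$ be the larger root of

$$p_\ell(p_\ell+1)=\Lambda_\ell+\epsilon^2-\tfrac32m^2 .$$

Separation of variables gives a Coulomb radial equation. For $p_\ell\ge0$, it has a solution that is bounded at $r=0$ and decays at infinity if and only if [6]

$$\frac{m^2}{4\epsilon}-\epsilon=n+1+p_\ell(\epsilon),\qquad n\in\{0,1,2,\dots\}.\tag{15}$$

The cloud is then $f_0=r^{p_\ell}e^{-\epsilon r}L_n^{(2p_\ell+1)}(2\epsilon r)\,S_\ell(\theta)$, with $L_n^{(\cdot)}$ a Laguerre polynomial.

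We call $(m,\ell,n)$ **admissible** if either

- $m\in\{1,2\}$, with any $\ell\ge m$ and $n\ge0$; or
- $3\le m\le6$, with $\ell=m+1$ and $n=0$.

We call it *even* or *odd* according to the parity of $\ell-m$, which is the parity of $f_0$ under $\theta\to\pi-\theta$. Let $\ell_0\in\{m,m+1\}$ be the lowest multipole of that parity. In all admissible cases

$$c_0:=\ell_0(\ell_0+1)-\tfrac32m^2\ge0,\qquad\text{and } c_0\ge2\text{ in the odd cases.}\tag{16}$$

Hence $p_\ell>0$. By monotonicity, (15) has exactly one positive root $\epsilon$, and $\epsilon<m/2$.

## III. Global quantities and surface gravity

In our variables, the formulae of [4] for the Komar angular momentum of a sphere and for the boson number are

$$J(s)=\frac18\int_0^\pi\Theta_\theta\,d\theta,\qquad \mathcal Q=\frac1{8m}\iint j\,ds\,d\theta .$$

The ansatz (9) fixes the horizon value $J_H=J(-\infty)=1$, and (4) gives $J=J(+\infty)=J_H+m\mathcal Q$. As in [2,4], we measure the amount of hair by $q=m\mathcal Q/J$. The area and surface gravity of the horizon are

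$$\mathcal A=\lim_{s\to-\infty}2\pi\int_0^\pi\sqrt{\Gamma X}\,d\theta,\qquad \kappa=\lim_{s\to-\infty}\frac{|\nabla N|}{\sqrt\Gamma}.\tag{17}$$

The system (1) is invariant under $(g,\Psi,\mu)\to(L^2g,\Psi,\mu/L)$ for constant $L>0$. We may therefore keep $J_H=1$, treat $\mu^2$ as an unknown, and rescale to a prescribed $\mu$ at the end.

## IV. Extremal hairy black holes

**Theorem 1.** *Fix $\mu>0$ and an admissible $(m,\ell,n)$. There are $q_*>0$ and a family of solutions of (1) of the form (2), indexed by $q=m\mathcal Q/J\in(0,q_*)$, with the following properties.*

1. *Each solution is smooth for $r>0$, including the axis, and is asymptotically flat. The scalar field is nonzero and decays exponentially, and $\omega=m\Omega_H<\mu$.*
2. *The end $r=0$ is a horizon with $\kappa=0$ and $\mathcal A=8\pi J_H$. Its near-horizon geometry is that of extremal Kerr. The metric and the field extend continuously through it, with $\Psi=0$ on it.*
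3. *In units $J_H=1$, the metric potentials, $\mu^2$ and $\phi/\sqrt q$ are real-analytic in $q$ up to $q=0$. At $q=0$ they give extremal Kerr and a nonzero multiple of the cloud $(m,\ell,n)$.*

**Theorem 2.** *For $q$ small enough, the following hold.*

1. *If $\ell=m\in\{1,2\}$, then $|\phi|\asymp r^p\sin^m\theta$ as $r\to0$, for some $p\in(0,\frac12)$. The curvature scalars stay bounded. However, $\int R_{ab}k^ak^b\,d\lambda=\infty$ along a congruence of ingoing null geodesics that reach the horizon at finite affine parameter $\lambda$. These geodesics cannot be continued in any $C^2$ extension.*
2. *If $\ell-m$ is odd, the solution extends through the horizon with $g\in C^{1,1}$ and $\Psi\in C^1$. The extension satisfies (1) in the sense of distributions and has locally bounded curvature. Behind the horizon, $\Psi=0$ and $g$ is exactly extremal Kerr.*

### A. Function spaces

Fix $\alpha\in(0,1)$ and $\gamma\in(0,\frac12)$ with $\gamma(\gamma+1)\le\epsilon^2/4$. Put

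$$w=r^\gamma(1+r)^{-\gamma-3/4},\qquad \varpi=r^\gamma e^{-\gamma r}.$$

Functions are extended evenly across $\theta=0,\pi$, and $C^{k,\alpha}$ is the space with bounded Hölder norm in $(s,\theta)$. We use two standard properties of even functions. First, they lift to $C^{k,\alpha}$ functions on $\mathbb R\times S^d$, with equivalent norms. Second, $\partial_\theta/\sin\theta$ maps $C^{k,\alpha}$ boundedly to $C^{k-2,\alpha}$, as one sees from $h_\theta/\theta=\int_0^1h_{\theta\theta}(s,t\theta)\,dt$.

Define the Banach algebra

$$\mathcal D=\{h\in C^{1,\alpha}:\ \partial_\theta h/\sin\theta\in C^{0,\alpha}\}.$$

Let $\mathcal Y^k$ consist of the functions $f$ with the parity of $f_0$ such that $f/\varpi$ is $C^{k,\alpha}$ on $\mathbb R\times S^{2m+2}$, measured in $(1+r)^2$ times the product metric. That metric is cylindrical at the horizon and Euclidean at infinity. Let $f_0^\perp\subset\mathcal Y^2$ be the orthogonal complement of $f_0$ for the measure $r\sin^{2m+1}\theta\,ds\,d\theta$.

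We pair the unknowns with the equations as follows.

| Unknown | Equation | Residual lies in |
|---|---|---|
| $\xi\in w\mathcal D$ | (11) | $w\mathcal D$ |
| $W-1\in wC^{2,\alpha}\oplus\mathbb R\,(1+r)^{-1}$ | (3) | $wC^{0,\alpha}$ |
| $(u,y)\in(wC^{2,\alpha})^2$ | (5), (12) | $(wC^{0,\alpha})^2$ |
| $\psi-\psi_0\in w\mathcal D$, zero on the axis | (8) | the same space |
| $(f-f_0,\ \mu^2)\in f_0^\perp\times\mathbb R$ | $(1+r)^{-2}\times$(13) | $\mathcal Y^0$ |

Under $\theta\to\pi-\theta$, the functions $\xi,W,u,\psi$ are even and $y$ is odd. Each residual has the parity of its unknown.

The next three lemmas are proved in Appendices A, B and C.

**Lemma 2.** *At extremal Kerr, the linearization of (5) and (12) in $(u,y)$ is an isomorphism between the spaces in the table.*

**Lemma 3.** *The map $(\dot f,c)\mapsto(1+r)^{-2}(\mathcal K\dot f-c\,\Sigma f_0)$ is an isomorphism from $f_0^\perp\times\mathbb R$ to $\mathcal Y^0$.*

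**Lemma 4.** *Solutions of the system in the table that are close to the Kerr point are smooth, including on the axis. All $(s,\theta)$ derivatives of $W,u,y,\xi,\psi/\sin^2\theta$ and $f$ are bounded, uniformly for small $\eta$.*

### B. Construction of the solutions

*Step 1: the equations define an analytic map.* The algebra $\mathcal D$ contains $C^{2,\alpha}$, and it contains $\sin\theta\,\partial_\theta h$ for every $h\in C^{2,\alpha}$. Hence $T_1\in C^{1,\alpha}$, while

$$T_2,\qquad \Upsilon,\qquad \frac{\Gamma}{(1+r)^2}=\frac{Ze^{u+\psi}\,\Upsilon}{(1+r)^2},\qquad \frac{(1+r)K}{r}$$

all lie in $\mathcal D$.

If $h\in\mathcal D$ vanishes on the axis, then $h/\sin^2\theta\in C^{0,\alpha}$. We apply this to $h=\Upsilon e^\psi-1$ and use $N^{-2}=Ze^u/(rW)^2$. It follows that $\mathcal U/(1+r)^2\in C^{0,\alpha}$.

The matter terms in (3), (5), (8) and (11) are $\eta$ times quadratic expressions in $f$ and $\nabla f$. They are regular on the axis because $m\ge1$. They are $O(r^{2\gamma})$ at the horizon and exponentially small at infinity.

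Next,

$$\frac{\sigma}{\partial\sigma}=\frac{2\sin\theta}{\Upsilon}\Big[\sin\theta\,(1+\partial_s\ln W)+i(\cos\theta+\sin\theta\,\partial_\theta\ln W)\Big].\tag{18}$$

So $\operatorname{Im}\mathcal C$ is $C^{1,\alpha}$, and it is odd about both poles and about the equator. Its integral in (8) therefore lies in $\mathcal D$ and vanishes at both poles.

The terms without matter in (5), (8) and (12) involve $W$ only through $\nabla\ln W\in wC^{1,\alpha}$, and Kerr solves these equations. Thus the residuals carry the weights listed in the table. They are built from bounded multilinear maps, exponentials and inverses. They therefore define a real-analytic map of the unknowns and $\eta$, near the point given by extremal Kerr, $f=f_0$, $\mu^2=m^2/4+\epsilon^2$ and $\eta=0$. The map vanishes at that point.

*Step 2: its derivative is invertible.* At $\eta=0$ the matter terms vanish, so the derivative in the unknowns is triangular in the order of the table. The diagonal blocks for $\xi$ and $\psi$ are the identity. Those for $(u,y)$ and $(f,\mu^2)$ are invertible by Lemmas 2 and 3.

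The remaining block is $P_4$. The Newtonian potential in $\mathbb R^4$ of a source $O(w/r^2)$ is a constant plus $O(r^\gamma)$ at the origin, and is $O(r^{-3/4})$ at infinity. Together with Schauder estimates, this gives surjectivity. Liouville's theorem gives injectivity.

The analytic implicit function theorem now yields a locally unique analytic curve of solutions for small $|\eta|$. We take $\eta>0$.

*Step 3: they solve the EKG system.* We integrate (12) from $s=-\infty$, where $G=O(r)$, and obtain

$$\partial_\theta K=-G\sin\theta\,T_1 .$$

The right side tends to zero at infinity, so $K$ converges there to a constant $\Omega_H$. Set $\Omega=\Omega_H-K$ and $\omega=m\Omega_H$. Then (10) holds, and (11) is equivalent to (4). Lemmas 4 and 1 give (1).

The function $(A^2/B^2-1)/\sin^2\theta$ is smooth and even, so $g$ is smooth on the axis. So is $\Psi$, which contains the factor $(\sin\theta\,e^{-i\varphi})^m$. By continuity in $\eta$, we have $\omega<\mu$.

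*Step 4: infinity and the parameter $q$.* We interpolate between the weighted bounds and Lemma 4. As $r\to\infty$, this shows that $N-1$, $A-1$, $B-1$ and $r\Omega$ are $O(r^{-2/3})$, together with all their $(s,\theta)$ derivatives.

Equation (3) then gives $W=1+O(r^{-2})$, and (5) gives $P_3\ln B=O(r^{-4/3})$. Using also (8), and iterating (4) twice, we find

$$N=1-\frac Mr+o(r^{-1}),\qquad A,\,B=1+\frac Mr+o(r^{-1}),\qquad \Omega=\frac{2J}{r^3}+o(r^{-3}).$$

Finally, $K_0=\frac12-\Omega_0>0$ for $r>0$, because $\Pi>4(1+r)$. Thus $q$ is an analytic function of $\eta$ with $q(0)=0$ and $q'(0)>0$, and it can serve as the parameter. This proves parts 1 and 3 of Theorem 1. Part 2 is proved in Section V A.

## V. Regularity at the horizon

We write $O_\infty(r^a)$ for a quantity that is $O(r^a)$ as $r\to0$, together with all its derivatives in $s$ and on the sphere. Decrease $\gamma$ slightly. By interpolation, the functions $u,y,\xi,f,W-W_H$ and $(\psi-\psi_0)/\sin^2\theta$ are then $O_\infty(r^\gamma)$, uniformly in $\eta$. Here $W_H$ is a constant close to $1$.

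### A. Near-horizon geometry and continuous extension

Up to factors $1+O_\infty(r^\gamma)$, we have

$$\Gamma=1+\cos^2\theta,\qquad X=\frac{4\sin^2\theta}{1+\cos^2\theta},\qquad K=\tfrac12W_Hr,\qquad N^2=\Gamma K^2 .$$

With $T=W_Ht/2$ and $\bar\varphi=\varphi-\Omega_Ht$, the near-horizon limit is therefore

$$(1+\cos^2\theta)\Big(-r^2dT^2+\frac{dr^2}{r^2}+d\theta^2\Big)+\frac{4\sin^2\theta}{1+\cos^2\theta}\,(d\bar\varphi+r\,dT)^2 .$$

This is the extremal Kerr throat [8]. The convergence is smooth, so curvature scalars are bounded. Equation (17) gives $\kappa=0$ and $\mathcal A=8\pi=8\pi J_H$.

To cross the horizon we use the metric $H^2(ds^2+d\theta^2)$, with $H=\sqrt\Gamma/N$. Its geodesics $\theta(s)$ obey

$$\theta''=(1+\theta'^2)(\partial_\theta\ln H-\theta'\,\partial_s\ln H),\qquad \nabla\ln H=(-1,0)+O_\infty(r^\gamma).$$

Start them on a small sphere $r=r_0$, with $\theta=\vartheta$ and $\theta'=0$, and integrate towards $s=-\infty$. The homogeneous linear equation is $\theta''=\theta'$, and $\gamma<1$. Variation of constants, applied to the equation and to its $\vartheta$ derivative, therefore gives

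$$\theta',\ \partial_\vartheta\theta'=O(r^\gamma),\qquad \partial_\vartheta\theta=1+O(r_0^\gamma).$$

So the geodesics foliate $r\le r_0$, and $\theta(s,\cdot)$ converges in $C^1$ as $s\to-\infty$.

Let $F$ be arclength along them, increasing outwards, with $F=-1$ at $r_0$. Then $F/H\to-1$. By the Gauss lemma,

$$H^2(ds^2+d\theta^2)=dF^2+H^2\mathcal J^2d\vartheta^2,\qquad \mathcal J=\frac{\partial_\vartheta\theta}{\sqrt{1+\theta'^2}} .$$

Define

$$t_+=t+F,\qquad x=-1/F,\qquad \tilde\varphi=\bar\varphi-I,\qquad I=\int_{-1}^FK\,dF',$$

where the integral is taken at fixed $\vartheta$. In these coordinates

$$g=-N^2dt_+^2+2\Gamma\frac{F^2}{H^2}\,dt_+dx+\Gamma\mathcal J^2d\vartheta^2+X\big(d\tilde\varphi+K\,dt_++\partial_\vartheta I\,d\vartheta\big)^2 .\tag{19}$$

At fixed $F$ we have $\partial_\vartheta K=O(r^{1+\gamma})$, while $dF=O(r^{-1})\,ds$ along the geodesics. So $\partial_\vartheta I$ converges uniformly. At the poles $\partial_\vartheta I\to0$ and $X/(\Gamma\mathcal J^2\sin^2\vartheta)\to1$, uniformly in $x$.

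Thus (19) is continuous and Lorentzian up to $x=0$. We extend it to $x<0$ by its boundary values, and we extend $\Psi$ by zero. The hypersurface $x=0$ is null, with generator $\partial_{t_+}=\partial_t+\Omega_H\partial_\varphi$. This completes the proof of Theorem 1. ∎

### B. Even hair with $\ell=m$

Near the horizon, the operator in (13) equals

$$\mathcal K_H=\partial_s^2+\partial_s+\mathcal L_{2m+2}-m(m+1)+\tfrac32m^2-\epsilon^2(1+\cos^2\theta)$$

plus a first-order operator with $O_\infty(r^\gamma)$ coefficients. Here $\epsilon^2=\mu^2-m^2/4$ refers to the hairy solution. For $m\le2$ the zeroth-order coefficient is negative, so the comparison principle holds on $r\le r_0$ for functions that vanish as $r\to0$.

Let $p=p_m(\epsilon)$, and choose $S_m>0$. Then

$$\mathcal K_H(r^aS_m)=[a(a+1)-p(p+1)]\,r^aS_m .$$

For $C$ large and $r_0$ small, $r^p(1-Cr^\gamma)S_m$ is therefore a positive supersolution and $r^p(1+Cr^\gamma)S_m$ is a subsolution. We choose $r_0$ below the first zero of $f_0$, so that $f>0$ on $r=r_0$ for small $\eta$. Comparison gives $f\asymp r^p$.

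At $\eta=0$ we have $p<\frac12$. Otherwise (15) would force $\epsilon<\frac16$ for $m=1$, and $\epsilon\le\frac12$ for $m=2$. In both cases $p(p+1)<c_0+2\epsilon^2<\frac34$, which is a contradiction. By continuity, $p<\frac12$ for small $\eta$.

In (19), the field $k^a=-g^{ab}\partial_bt_+=-N^{-2}(\partial_F)^a$ is null and affinely geodesic. The affine distance to the horizon is $|\lambda|\asymp x\asymp r$, and

$$R_{ab}k^ak^b=8\pi\,|d\Psi/d\lambda|^2\ge(d\phi/d\lambda)^2 .$$

If this were integrable, the Cauchy–Schwarz inequality would give $\phi=O(r^{1/2})$. Off the axis that contradicts $|\phi|\asymp r^p$. This proves part 1 of Theorem 2.

### C. Odd hair

We use the following standard property of the flat Laplacian.

> **(S)** Let $d\ge3$. Suppose that $h=o(r^{2-d})$ and $P_dh=O_\infty(r^a)$ as $r\to0$, where $a>2-d$ is not an integer. Then $h$ is a harmonic polynomial of degree less than $a$, plus $O_\infty(r^a)$. The polynomial is zero if $a<0$.

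*Step 1: decay of the field.* Let $\chi>0$ be the angular barrier of Appendix B. Since $c_0\ge2$,

$$\mathcal K_H(r^a\chi)\le\big[a(a+1)-2-\epsilon^2/2+O(\eta)\big]\,r^a\chi .$$

So there is $p'\in(1,\frac32)$ such that $r^a\chi$ is a strict supersolution of (13) near the horizon for all $0<a\le p'$. The choice $a=\gamma/2$ justifies the comparison principle on the hemisphere, where $f$ vanishes at the equator. The choice $a=p'$ then gives $f=O(r^{p'})$, and Schauder estimates give $f=O_\infty(r^{p'})$. Consequently $\xi$ and all matter terms are $O_\infty(r^{2p'})$, with $2p'>2$.

*Step 2: comparison with Kerr.* By (3), (S) and equatorial symmetry, there is a constant $c$ such that

$$W=W_H\Big(1+c\,r^2\,\frac{\sin3\theta}{\sin\theta}\Big)+O_\infty(r^{2p'}).$$

For $\varrho>0$, let $g^*$ be extremal Kerr, written in corotating coordinates and pulled back by

$$e^\zeta\mapsto\varrho\,(e^\zeta+c\,e^{3\zeta}),\qquad t\mapsto W_Ht/\varrho,\qquad \bar\varphi\mapsto\bar\varphi .$$

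For small $r$ this is a vacuum solution of the form (9), with $\xi^*=0$ and $W-W^*=O_\infty(r^{2p'})$.

Put $\delta=(u-u^*,\,y-y^*)$, and subtract (5) and (12) for the two solutions. If $\delta=O_\infty(r^a)$, we obtain

$$L_H\delta=O_\infty(r^{a+\gamma})+O_\infty(r^{2p'}),\tag{20}$$

where $L_H$ is the limit at $r=0$ of the operator in Lemma 2.

By (A5), $L_H$ splits into $P_3$ acting on a component $z_1$ and $P_7$ acting on $z_2/(r^2\sin^2\theta)$. The component $z_1$ is odd about the equator. Hence the only homogeneous solutions with order in $(0,3)$ are

$$(z_1,z_2)=(r\cos\theta,\,0)\qquad\text{and}\qquad(z_1,z_2)=(0,\,r^2\sin^2\theta).$$

First take $\varrho=1$. Finitely many applications of (20) and (S) give $\delta=c_1(r\cos\theta,0)+O_\infty(r^{a})$ in these components, for some $a>1$. The remainder estimates are uniform in $\eta$, and the solution tends to Kerr as $\eta\to0$. So $c$ and $c_1$ tend to zero.

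The explicit Kerr functions give, at $r=0$,

$$\partial_r\ln X_0=\frac{2\cos^2\theta}{1+\cos^2\theta},\qquad \frac{\partial_rY_0}{X_0}=\frac{\cos\theta\sin^2\theta}{1+\cos^2\theta}.$$

This is exactly $(z_1,z_2)=(\cos\theta,0)$. The choice $\varrho=1+c_1>0$ therefore removes the term of order $r$ from $\delta$. Continuing the iteration gives $\delta=O_\infty(r^2)$.

The definition of $K$ and Eq. (8) now show that $K/K^*-1$ and $(\psi-\psi^*)/\sin^2\theta$ are $O_\infty(r^2)$. Thus $h=g-g^*$ is $O_\infty(r^2)$ in the coframe $(r\,dt,\ dr/r,\ dx^i)$, where $x^i$ are local coordinates on the $(\theta,\bar\varphi)$ sphere.

*Step 3: a regular chart.* Pass to the corotating ingoing Kerr coordinates $(t_+,r,x^i)$ of $g^*$. In them $g^*$ is smooth across $r=0$, with

$$g^*_{++}=O(r^2),\qquad g^*_{+i}=O(r),\qquad g^*_{+r}\neq0 .$$

The change of coordinates adds $O(r^{-2})\,dr$ to $dt$ and $O(r^{-1})\,dr$ to $d\bar\varphi$. Hence $h_{rr}=O_\infty(1)$ and $h_{ri}=O_\infty(r)$, while all other components are $O_\infty(r^2)$.

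We pull $g$ back by three further maps, keeping $g^*$ fixed. All integrations start at $r=0$.

1. Shift $t_+$ by $\varsigma$, where $\partial_r\varsigma=-h_{rr}/(2g^*_{+r})$. Then $\varsigma=O_\infty(r)$. This makes $h_{rr}=O_\infty(r^2)$ and preserves the orders of the other components.
2. Move the points of each sphere by the exponential of the vector field $\varsigma^i$, where $g^*_{ik}\,\partial_r\varsigma^k=-h_{ri}$. Then $\varsigma^i=O_\infty(r^2)$. This makes $h_{rr}=O_\infty(r)$ and every other component $O_\infty(r^2)$.
3. Repeat the first map. Now $\varsigma=O_\infty(r^2)$, and every component of $h$ becomes $O_\infty(r^2)$.

In the final chart, $h$ and its first derivatives vanish at $r=0$, and its second derivatives are bounded. Setting $g=g^*$ for $r\le0$ therefore gives a $C^{1,1}$ metric.

The phase of $\Psi$ is $-m\bar\varphi$, so $\Psi=O_\infty(r^{p'})$ in this chart. Its extension by zero is $C^1$ and has locally integrable second derivatives. Equations (1) hold on both sides, and no derivative in them produces a term supported at $r=0$. This proves part 2 of Theorem 2. ∎

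## VI. Comparison with previous studies

The sequences of [4] have $m=1$, a nodeless field and $\kappa>0$. Theorem 1 gives the case $\kappa=0$ in the same coordinates. Its branch $(1,1,0)$ starts at Hod's value $\mu M\simeq0.526$ [6]. The theorem also gives infinitely many excited branches. For $\ell=m$ and small $q$, the field changes sign between $n+1$ successive spheres, as $f_0$ does, so it has at least $n+1$ nodal domains.

The closest rigorous result is [5], which requires a nondegenerate horizon. From [5,7] we take the use of $\mu^2$ as an eigenvalue, the twist formulation with matter, and the first-order equation for the conformal factor. Dividing the field by its amplitude is the device of Crandall and Rabinowitz [9]. Lifting axisymmetric equations to higher dimensions is also well known [10].

Identity (A2) below is Carter's linearized identity [11]. The vacuum throat and its linearized equations were studied in [12]. The zero mode that we exclude by parity corresponds to their conical-singularity parameter.

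Unbounded radial derivatives of extremal clouds were discussed in [13]. Divergent tidal forces with finite curvature scalars were seen numerically for hairy anti-de Sitter BH's [14], and have been related to near-horizon exponents [15]. Theorem 2 proves this behavior for exact asymptotically flat EKG solutions, and shows that it is absent for odd hair. Parity-odd hairy BH's were computed numerically in [16].

## VII. Conclusions and outlook

Extremal Kerr admits nonlinear synchronized scalar hair. This answers the extremal case of the question in [5] and supplies the configurations left open in [4]. The fundamental branches have a continuous horizon with a null curvature singularity. The odd branches have a horizon that can be crossed with bounded curvature.

The construction is local in $q$, and $q_*$ is not explicit. We have not shown that these branches are limits of the subextremal sequences. We also do not claim that the continuous extension in the even case solves (1) across the horizon.

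For $m\ge3$ the clouds with $\ell=m$ cannot be bounded at the horizon (Appendix B), so the corresponding branches would need a different starting point. That case, the continuation to large $q$, and stability are not addressed here.

## Appendix A: Linearized equations around extremal Kerr

We prove Lemma 2. Put $\mathbf a=\nabla X_0/X_0$, $\mathbf b=\nabla Y_0/X_0$ and $v=(v_1,v_2)=(u,\sin^2\theta\,y)$. With $\operatorname{div}=\sigma_0^{-1}\nabla\cdot\sigma_0$, the vacuum equations are

$$\operatorname{div}\mathbf a=-|\mathbf b|^2,\qquad \operatorname{div}\mathbf b=\mathbf a\cdot\mathbf b .$$

The linearizations of (5), and of $\sin^2\theta$ times (12), are

$$\begin{aligned}L_1v&=P_3v_1+2\mathbf b\cdot(\nabla v_2+\mathbf a v_2)-2|\mathbf b|^2v_1,\\ L_2v&=P_3v_2-(|\mathbf a|^2+|\mathbf b|^2)v_2-2\mathbf b\cdot\nabla v_1 .\end{aligned}\tag{A1}$$

Write $Dv=(\nabla v_1+\mathbf bv_2,\ \nabla v_2-\mathbf bv_1)$. Expanding both sides verifies

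$$\tfrac12P_3|v|^2=|Dv|^2+|\mathbf bv_1-\mathbf av_2|^2+v\cdot Lv .\tag{A2}$$

**The throat.** At $r=0$ we have $\mathbf a_s=\mathbf b_s=0$ and

$$\mathbf a_\theta+i\mathbf b_\theta=\frac{2U}{\sin\theta},\qquad U=\frac{2\cos\theta+i\sin^2\theta}{1+\cos^2\theta},\qquad |U|=1,\qquad \partial_\theta U=i\mathbf b_\theta U .$$

Define $z_1+iz_2=\bar U(v_1+iv_2)$. The map $(u,y)\mapsto(z_1,z_2/\sin^2\theta)$ is smooth and has determinant $1$. The function $z_1$ is odd about the equator, so it has mean zero. At $r=0$, therefore,

$$\int_{S^2}\big(|D_\theta v|^2+|\mathbf b_\theta v_1-\mathbf a_\theta v_2|^2\big)=\int_{S^2}\Big(|\partial_\theta z|^2+\frac{4z_2^2}{\sin^2\theta}\Big)\ge2\int_{S^2}|v|^2 .\tag{A3}$$

The coefficients $\mathbf a_\theta,\mathbf b_\theta$ differ from their limits by $O(r)$, uniformly in $\theta$. So for some $r_0>0$ and all $r\le r_0$,

$$\int_{S^2}\big(|D_\theta v|^2+|\mathbf b_\theta v_1-\mathbf a_\theta v_2|^2\big)\ge\int_{S^2}|v|^2 .\tag{A4}$$

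In the same components, the limit of (A1) is

$$L_H(z_1,z_2)=\Big(P_3z_1,\ P_3z_2-\frac{4z_2}{\sin^2\theta}\Big)=\Big(P_3z_1,\ r^2\sin^2\theta\;P_7\frac{z_2}{r^2\sin^2\theta}\Big).\tag{A5}$$

**A model operator.** Let

$$L^0v=\big(P_3v_1-2v_1,\ P_3v_2-4v_2/\sin^2\theta\big).$$

On $(u,y)$ it acts as $P_3-2$ and $\partial_s^2+\partial_s+\mathcal L_6-6$.

The function $\varkappa=\partial_s\ln w$ decreases from $\gamma$ to $-\frac34$. Hence

$$w''+w'\le(\varkappa^2+\varkappa)\,w\le\tfrac34w .$$

So $w$ is a strict supersolution for both components. Solving on finite cylinders and passing to the limit shows that $L^0$ is onto.

**A uniform estimate.** For $0\le\nu\le1$, put $L^\nu=\nu L+(1-\nu)L^0$. Let $\|L^\nu v\|$ denote the norm of $(L_1^\nu v,\ L_2^\nu v/\sin^2\theta)$ in $(wC^{0,\alpha})^2$, and let $E(s)=\|v(s,\cdot)\|_{L^2(S^2)}$.

We integrate (A2), and its analogue for $L^0$, over the sphere. We then use (A4) and $E'^2\le\int|D_sv|^2$, which also holds with $\partial_s$ in place of $D_s$. Wherever $E>0$, this gives

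$$E''+E'-\mathbf 1_{r\le r_0}E\ge-Cw\,\|L^\nu v\| .$$

Let $\tilde w$ be a translate of $w$ in $s$ whose logarithmic derivative is at most $-\frac12$ on $r\ge r_0$. Then $\tilde w\asymp w$, and

$$\tilde w''+\tilde w'-\mathbf 1_{r\le r_0}\tilde w\le-\tfrac3{16}\tilde w .$$

Both $E$ and $\tilde w$ vanish at the two ends. For $C'$ large, $E-C'\|L^\nu v\|\,\tilde w$ cannot have a positive maximum. Thus

$$E\le C''w\,\|L^\nu v\| .\tag{A6}$$

The first equation is elliptic for $u$ on $\mathbb R\times S^2$, and contains at most first derivatives of $y$, with bounded smooth coefficients. The second, divided by $\sin^2\theta$, is elliptic for $y$ on $\mathbb R\times S^6$. It contains $u$ only through $\partial_su$ and $\partial_\theta u/\sin\theta$. Applying Schauder estimates [17] first to $u$ and then to $y$ gives

$$\|(u,y)\|_{wC^{2,\alpha}}\le C\big(\|L^\nu v\|+\|(u,y)\|_{wC^{1,\alpha}}\big).$$

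On each cell $|s-s_0|\le1$, compactness bounds the $C^{1,\alpha}$ norm of $(u,y)$ by a small multiple of its $C^{2,\alpha}$ norm plus a constant times $\|v\|_{L^2}$. With (A6), this yields $\|(u,y)\|_{wC^{2,\alpha}}\le C\|L^\nu v\|$, uniformly in $\nu$. The method of continuity proves Lemma 2. ∎

## Appendix B: Scalar clouds

We prove Lemma 3.

**Fredholm property.** In the even case, put $\chi=1$. In the odd case we work on the northern hemisphere with Dirichlet conditions, and take $\chi$ to be the first Dirichlet eigenfunction of a slightly larger polar cap of $S^{2m+2}$. In both cases $\chi$ is bounded below by a positive constant, and we can arrange that

$$\mathcal L_{2m+2}\,\chi\le-\big[\ell_0(\ell_0+1)-m(m+1)-\epsilon^2/2\big]\chi .$$

Also $\varpi''+\varpi'\le\gamma(\gamma+1)(1+r)^2\varpi$. By (14) and (16),

$$\big(\mathcal K-\tfrac12m^2r\big)(\varpi\chi)\le-\tfrac14\epsilon^2(1+r)^2\,\varpi\chi .$$

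This barrier, exhaustion and Schauder estimates show that $(1+r)^{-2}(\mathcal K-\frac12m^2r)$ maps $\mathcal Y^2$ onto $\mathcal Y^0$. The same barrier with $\gamma/2$ in place of $\gamma$ dominates every element of $\mathcal Y^2$ at both ends, which gives injectivity.

Multiplication by $r/(1+r)^2$ is compact from $\mathcal Y^2$ to $\mathcal Y^0$. Hence $(1+r)^{-2}\mathcal K$ is Fredholm of index zero.

**The kernel.** We have $f_0\in\mathcal Y^2$, because $p_\ell>\gamma$ and $\epsilon>\gamma$. Expanding in the $S_{\ell'}$ shows that the kernel is spanned by the clouds of the given parity that satisfy (15) with this $\epsilon$. We show that there is only one.

If $\ell=\ell_0$ and $n=0$, this follows from $p_{\ell'}>p_{\ell_0}$ for $\ell'>\ell_0$. Otherwise $m\le2$. Suppose that two multipoles $\ell<\ell'$ of equal parity both satisfy (15), and put $d_\ell=\ell-p_\ell$. Then $d_\ell-d_{\ell'}$ is an integer. Moreover

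$$d_\ell(2\ell+1-d_\ell)=D_\ell,\qquad\text{where}\quad 0<\tfrac32m^2-2\epsilon^2<D_\ell<\tfrac32m^2 ,$$

and likewise for $\ell'$.

It follows that $d_\ell>0$, and that $d_\ell<1$ except when $m=\ell=2$. In particular $0<d_{\ell'}<1$, so (15) gives $\epsilon<m^2/(4\ell')$. Consequently

$$\frac{D_\ell}{D_{\ell'}}>1-\frac1{3\ell'^2}>1-\frac2{2\ell'+1}>\frac{\ell+1+p_\ell}{\ell'+1+p_{\ell'}} .$$

Since $d_\ell=D_\ell/(\ell+1+p_\ell)$, this says $d_\ell>d_{\ell'}$. So $0<d_\ell-d_{\ell'}<1$ unless $m=\ell=2$.

In that last case $\epsilon<\frac14$, so $p_2<2\epsilon^2<\frac18$. Also $d_{\ell'}<\frac68$, and therefore $1<d_2-d_{\ell'}<2$. In every case the difference is not an integer, which is a contradiction.

**The range.** The operator $\mathcal K$ is symmetric on $\mathcal Y^2$ for the measure $r\sin^{2m+1}\theta\,ds\,d\theta$, since the boundary terms vanish at both ends. Its range has codimension one, so it is the orthogonal complement of $f_0$. The function $\Sigma f_0$ is not orthogonal to $f_0$. Lemma 3 follows. ∎

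**Remark.** For $m\ge3$ there is no bounded, exponentially decaying cloud with $\ell=m$. Boundedness requires $p_m\ge0$, and a constant trial function gives $\Lambda_m\le m(m+1)+\epsilon^2/(2m+3)$. Together with (15), this gives

$$\frac{2m+4}{2m+3}\,\epsilon^2\ge\frac{m^2}2-m,\qquad \epsilon^2+\epsilon\le\frac{m^2}4 .$$

For $m=3$, the first inequality gives $\epsilon^2\ge1.35$, which contradicts the second. For $m\ge4$, the two together give $\epsilon\ge2m+3$, which contradicts $\epsilon<m/2$.

## Appendix C: Smoothness of the solutions

We prove Lemma 4. As shown in Step 3 of Section IV B, without using smoothness, Eqs. (10) and (4) hold. In particular $\Omega\in C^{2,\alpha}$.

Suppose that locally $W,u,\Omega,f\in C^{k+1,\alpha}$ and $\psi\in C^{k,\alpha}$. This is true for $k=1$. We gain one derivative in the following order.

1. The right side of (3) is $C^{k,\alpha}$. Schauder estimates on $\mathbb R\times S^3$ give $W\in C^{k+2,\alpha}$.
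2. Then $\cot\theta\,\partial_\theta\ln W\in C^{k,\alpha}$, so (5), read on $\mathbb R\times S^2$, gives $u\in C^{k+2,\alpha}$.
3. Equation (4), divided by $X^2/\sigma$ and read on $\mathbb R\times S^4$, gives $\Omega\in C^{k+2,\alpha}$.
4. By (7), (8) and (18), $\partial_\theta\psi/\sin\theta\in C^{k,\alpha}$. Hence $\psi/\sin^2\theta$ and $\mathcal U$ are $C^{k,\alpha}$, and (13) gives $f\in C^{k+2,\alpha}$.
5. Equation (8) is now an ordinary differential equation $\partial_\theta\psi=F_1+F_2e^\psi$, with $F_1,F_2\in C^{k+1,\alpha}$ and $\psi(s,0)=0$. So $\psi\in C^{k+1,\alpha}$.

By induction, all these functions are smooth. Then $\xi$ is smooth by (11), and $y$ is smooth by (12), read on $\mathbb R\times S^6$.

The estimates are uniform over the cells $|s-s_0|\le1$ and for small $\eta$. Near the horizon, we apply item 3 to $K/r$. Near infinity, we apply the estimate for $f$ on Euclidean unit balls, and the resulting powers of $r$ are absorbed by its exponential decay. ∎
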